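\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks,allcolors=blue]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fn}{\mathfrak n}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\var}{var}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Endpoint regularization and intermittency in the Kraichnan model}
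\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study inviscid transport on $\R^d$ by Kraichnan noise of regularity $\alpha\in(0,1)$, throughout the diffusive range of compressibilities. We first remove the losses from the anomalous regularization theorem of Drivas, Galeati and Pappalettera: $L^2_x$ data gain exactly $1-\alpha$ derivatives, in the Besov sense and at the optimal rate, and Yaglom's law holds at every time and in every direction. We then go beyond second moments. The scaling exponents of the structure functions satisfy $\zeta_p>p(1-\alpha)$ for $1\le p<2$ and $\zeta_p<p(1-\alpha)$ for every $p>2$, so the scalar is intermittent. The exponents saturate if and only if $\alpha>1/2$, and they grow like $(\log p)^{1-2\alpha}$ if $\alpha<1/2$. For $\alpha\le1/2$, every $L^2_x$ datum becomes almost surely H\"older continuous.
\end{abstract}

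\maketitle
\tableofcontents

\section{Introduction}

This paper concerns a scalar $\theta$ on $\R^d$, $d\ge2$, carried without molecular diffusion by a rough random velocity:
\begin{equation}\label{STE}\tag{STE}
\dd\theta+\circ\dd W\cdot\nabla\theta=0 .
\end{equation}
Here $W$ is the Kraichnan noise \cite{Kr68}. It is the centered Gaussian field with $\E[W(t,x)\otimes W(t',x')]=(t\wedge t')\mathsf C(x-x')$, where
\[
\hat{\mathsf C}(\xi)\propto(|\xi|^2+m_0^2)^{-\frac d2-\alpha}\Big[(1-\eta)\,\hat\xi\otimes\hat\xi+\frac{\eta}{d-1}(I_d-\hat\xi\otimes\hat\xi)\Big],\qquad \hat\xi=\frac{\xi}{|\xi|}.
\]
The parameter $\alpha\in(0,1)$ is the spatial regularity, $m_0>0$ is an infrared cut-off, and $\eta\in[0,1]$ equals $1$ exactly when $W$ is divergence-free. Le Jan and Raimond \cite{LR02} constructed the unique solution adapted to $W$ for each $\theta_0\in L^2_x$. They showed that trajectories split spontaneously in the \emph{diffusive regime}
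\begin{equation}\label{eq:regime}
\eta>1-\frac d{4\alpha^2}.
\end{equation}
We assume \eqref{eq:regime} throughout, and nothing else about the parameters.

Regularity will be measured by the structure functions
\[
S_p(t,z):=\E\|\delta_z\theta_t\|_{L^p_x}^p,\qquad \delta_zf:=f(\cdot+z)-f .
\]
Two particles at distance $r\le1$ need a time of order $r^{2-2\alpha}$ to double their distance. Accordingly we set
\[
\gamma:=2-2\alpha,\qquad \ell_t:=(1\wedge t)^{1/\gamma}.
\]

\subsection{Main results}
Anomalous regularization by incompressible Kraichnan noise was found in \cite{CM23,GGM24}. Drivas, Galeati and Pappalettera \cite[Theorem 1.3]{DGP25} extended it to the range \eqref{eq:regime}. For small $\delta>0$ and $\|\theta_0\|_{L^2_x}=1$, they proved that $\E\|\theta_t\|^2_{H^{1-\alpha-\delta}_x}$ is locally integrable in time, and that
\[
\E\|\theta_t\|^2_{H^{1-\alpha-\delta}_x}\lesssim(1\wedge t)^{-\frac1{1-\alpha}-\delta},\qquad
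\E\|\theta_t\|^2_{L^\infty_x}\lesssim(1\wedge t)^{-\frac d{2(1-\alpha)}-\delta}.
\]
They showed that $H^{1-\alpha}_x$ is not reached. For $\eta=1$ they also obtained Yaglom's law, averaged over times and directions. Our first result is the sharp form of their theorem.

\begin{theorem}\label{thm:endpoint}
For all $\theta_0\in L^2_x$, $t>0$, $|z|\le1$ and $s\in(0,1-\alpha)$,
\begin{gather}
S_2(t,z)\le C\,\frac{|z|^{2-2\alpha}}t\,\|\theta_0\|_{L^2_x}^2,\qquad
\int_0^\infty S_2(u,z)\dd u\le C|z|^{2-2\alpha}\|\theta_0\|_{L^2_x}^2,\label{eq:endpoint}\\
\E\|\theta_t\|^2_{H^s_x}\le C_s(1\wedge t)^{-\frac s{1-\alpha}}\|\theta_0\|_{L^2_x}^2,\qquad
\E\|\theta_t\|^2_{L^\infty_x}\le C(1\wedge t)^{-\frac d{2(1-\alpha)}}\|\theta_0\|_{L^2_x}^2.\label{eq:smoothing}
\end{gather}
The mean energy is $C^1$ on $(0,\infty)$. With the constant $\tilde c>0$ given by \eqref{eq:ctilde}, for every $\theta_0\ne0$ and every $t>0$,
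\begin{equation}\label{eq:yaglom}
\tilde c\,\lim_{z\to0}\frac{S_2(t,z)}{|z|^{2-2\alpha}}=-\frac{\mathrm d}{\mathrm dt}\E\|\theta_t\|_{L^2_x}^2\in(0,\infty).
\end{equation}
\end{theorem}

All the rates as $t\to0$ are optimal, see Remark \ref{rem:optimal}. For incompressible noise, the time-integrated endpoint regularity is due to \cite{DGP25}, and the lossless $L^\infty_x$ rate to Galeati, Luongo and Pappalettera \cite{GLP26}, who also treat active scalars. Rowan \cite{Ro25} obtained regularization, sharp up to logarithms, for a broad class of noises that need not be isotropic; see also \cite{LT26}. The second-order scaling for compressible noise was computed formally in \cite{GV00}.

The regularity estimates in these works concern $p=2$, where a closed equation for the two-point correlation is available. To describe the other moments, fix $t>0$ and $\theta_0\in L^1_x\cap L^\infty_x$, $\theta_0\ne0$, and define
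\[
\zeta_p^-:=\liminf_{z\to0}\frac{\log S_p(t,z)}{\log|z|},\qquad
\zeta_p^+:=\limsup_{z\to0}\frac{\log S_p(t,z)}{\log|z|}.
\]
By \eqref{eq:yaglom}, $\zeta_2^\pm=2(1-\alpha)$. Dimensional analysis suggests $\zeta_p^\pm=p(1-\alpha)$ for all $p$. This fails for every $p\neq2$.

\begin{theorem}\label{thm:anomalous}
There is $\eps_0>0$, depending only on the noise, such that
\begin{equation}\label{eq:L1}
S_1(t,z)\le C(|z|/\ell_t)^{1-\alpha+\eps_0}\|\theta_0\|_{L^1_x}.
\end{equation}
Moreover,
\[
\zeta_p^-\ge p(1-\alpha)+\eps_0(2-p)\quad(1\le p\le2),\qquad
\zeta_p^+\le p(1-\alpha)-\eps_0(p-2)\quad(p\ge2).
\]
\end{theorem}

In particular, the flatness $S_4/S_2^2$ diverges at least like a negative power of $|z|$. This \emph{anomalous scaling} was discovered in \cite{GK95,CFKL95,SS95}, through expansions for small $\alpha$, large $d$ and $\alpha$ near $1$. We refer to \cite{FGV01} for a review, to \cite{LCT26} for recent simulations, and to \cite{Ha03} for rigorous upper bounds on multipoint correlations. We know of no earlier proof of it.

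The same phenomenology predicts that the exponents \emph{saturate}, that is, stay bounded as $p\to\infty$. This is supported by the instanton computations \cite{Ch97,BL98} and the simulations \cite{CLMV00}, although a different approximation led Dombre \cite{Do10} to logarithmic growth when $d=2$. We find that the answer depends on $\alpha$.

\begin{theorem}\label{thm:high}
There are $c,C>0$, depending only on the noise, such that the following holds for $p\ge2$.
\begin{enumerate}
\item If $\alpha<1/2$, then $c(\log p)^{1-2\alpha}\le\zeta_p^-\le\zeta_p^+\le C(\log p)^{1-2\alpha}$.
\item If $\alpha=1/2$, then $\zeta_p^+\le C(\log\log(p+2))^2$, and $\zeta_p^-\to\infty$ as $p\to\infty$.
\item If $\alpha>1/2$, then $2-2\alpha\le\zeta_p^-\le\zeta_p^+\le C$.
\end{enumerate}
Thus the exponents saturate if and only if $\alpha>1/2$.
\end{theorem}

The estimates behind the lower bounds upgrade the boundedness in \eqref{eq:smoothing} to continuity.

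\begin{cor}\label{cor:holder}
If $\alpha\le1/2$, there is $h>0$ such that, for all $\theta_0\in L^2_x$ and $t>0$,
\[
\E\|\theta_t\|_{C^h_x}^2\le C(1\wedge t)^{-\frac{d+2h}{2(1-\alpha)}}\|\theta_0\|_{L^2_x}^2 .
\]
\end{cor}

Our proofs are Lagrangian. They start from a function $\phi(r)\asymp r^\gamma$, for small $r$, such that $\phi(|Z_t|)-t$ has constant mean, where $Z$ is the separation of two particles. This statistical conservation law is familiar from \cite{BGK98}, and approximations of $\phi$ are used in \cite[Sections 4 and 6]{DGP25}. A coupling in the variable $\phi$ gives Theorem \ref{thm:endpoint}. The same law shows that a quadratic functional of the difference of two transition kernels is nearly a martingale. We prove that it fluctuates by a definite amount at every scale, so that the mean of its square root decays geometrically. This gives Theorem \ref{thm:anomalous}. The argument is a fractional moment method, as used for directed polymers \cite{CSY03}, combined with an inequality of Doeblin--Fortet type.

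\begin{remark}[On the threshold $\alpha=1/2$]
In time $\ell^\gamma$, a particle spreads over a distance $\ell$ within a fixed realization of the flow. By always following the better of two branches, one can therefore move through the fluid with speed $\ell^{2\alpha-1}$. This diverges as $\ell\to0$ if $\alpha<1/2$, and it forces the transition kernels from different points to overlap. If $\alpha>1/2$, the kernels are instead compactly supported (Lemma \ref{lem:cloud}), and two of them can be kept apart at a bounded cost per scale.
\end{remark}

\begin{remark}[What is not proved]
We treat the unforced inviscid problem for the Kraichnan covariance, whereas the physical predictions are usually stated for forced stationary states. We do not prove that $\zeta_p^-=\zeta_p^+$, and we do not determine the exact growth of the exponents at $\alpha=1/2$. Almost sure continuity for $\alpha>1/2$ remains open.
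\end{remark}

\subsection{Structure of the paper}
Section \ref{sec:prelim} recalls the facts we use from the literature. Theorem \ref{thm:endpoint} is proved in Section \ref{sec:endpoint}. Section \ref{sec:particles} contains two tools, one for merging transition kernels and one for separating them. They are combined in Section \ref{sec:anomalous} to prove Theorem \ref{thm:anomalous}, and in Section \ref{sec:high} to prove Theorem \ref{thm:high} and Corollary \ref{cor:holder}. A martingale estimate is deferred to Appendix \ref{app}.

\section{Preliminaries}\label{sec:prelim}

Unless otherwise indicated, $c$ and $C$ depend only on the noise and may change from line to line. Balls are closed and $\sigma$-fields are complete. We write $\|\sigma\|$ for the total variation norm, and $\langle M\rangle$ for the trace of the bracket of a vector martingale. The space $\cM_0$ consists of the finite signed measures with total mass zero and finite second moment.

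\subsection{The covariance}
Let $Q:=\mathsf C(0)-\mathsf C$. By \cite[Appendix A]{DGP25}, $\mathsf C(0)$ is a positive multiple of $I_d$ and
\[
Q(z)=b_L(|z|)\,\hat z\otimes\hat z+b_N(|z|)(I_d-\hat z\otimes\hat z).
\]
The functions $b_L,b_N$ are smooth on $(0,\infty)$ and comparable to $(1\wedge r)^{2\alpha}$. As $r\to0$,
\begin{equation}\label{eq:b}
b_L(r)=c_Lr^{2\alpha}+O(r^2),\quad b_N(r)=\beta c_Lr^{2\alpha}+O(r^2),\quad
\beta=\frac{d-1+2\alpha\eta}{(d-1)(1+2\alpha-2\alpha\eta)},
\end{equation}
where $c_L>0$, and these expansions can be differentiated twice. Condition \eqref{eq:regime} is equivalent to
\begin{equation}\label{eq:ctilde}
\tilde c:=c_L(1-\alpha)\big(1-2\alpha+(d-1)\beta\big)>0 .
\end{equation}

\subsection{Kernels and particles}
Let $K_{s,t}(x)=K_{s,t}(x,\mathrm dy)$ be the unique $W$-adapted solution of $\dd\mu+\nabla\cdot(\mu\circ\mathrm dW)=0$ with $\mu_s=\delta_x$. We use the jointly measurable version obtained from $K_{0,t-s}(0)$ by shifting the noise. We write $K_t=K_{0,t}$, let kernels act on functions by $K_tf$ and on measures by $\sigma K_t$, and denote by $\bar K_t(x)$ the barycenter of $K_t(x)$. The following facts come from \cite{LR02,LR04}; see also \cite[Propositions 2.5, 2.9, 2.10 and Lemma 2.11]{DGP25}.

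\begin{itemize}
\item[(K1)] $K_{s,t}$ is a probability kernel determined by the increments of $W$ on $[s,t]$. Its law depends only on $t-s$ and is invariant under Euclidean isometries. For each $x$ and $s\le u\le t$, almost surely $K_{s,t}(x)=K_{s,u}(x)K_{u,t}$.
\item[(K2)] For each $t$, $\theta_t$ has the law of $K_t\theta_0$. Moreover $\E K_t=P_t$, the heat semigroup generated by $\frac12\mathsf C(0):D^2$. In particular $\E\|K_tf\|^p_{L^p_x}\le\|f\|_{L^p_x}^p$ for $p\ge1$.
\item[(K3)] Given $x_1,\dots,x_n$, there are \emph{particles} solving $\dd X^i=\dd W(X^i)$, $X^i_0=x_i$, on a filtered extension where $W$ remains a Wiener process. Given $W$, they are independent and $X^i_t$ has law $K_t(x_i)$.
\end{itemize}

To see (K3), take weak solutions of the SDE and glue them conditionally independently over $W$, as in the Yamada--Watanabe argument. By It\^o's formula their conditional laws solve the continuity equation, so uniqueness identifies them. The starting points may also be random and independent of $W$.

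Let $Z^z$ be the difference of two particles started at $z$ and $0$. It is a martingale with matrix bracket $2Q(Z^z)\dd t$. Any continuous local martingale $Z$ with $Z_0=z$ and $\dd\langle Z\rangle\le C|Z|^{2\alpha}\dd t$ satisfies
\begin{equation}\label{eq:pair}
\Big\|\sup_{s\le t}|Z_s-z|\Big\|_{L^q_\omega}\le C\big(\sqrt{qt}\,|z|^\alpha+(qt)^{1/\gamma}\big),\qquad q\ge2 .
\end{equation}
Indeed, after localization, the Burkholder--Davis--Gundy inequality bounds the left-hand side $y$ by $C\sqrt{qt}(|z|+y)^\alpha$. By Jensen's inequality, the bound at time $t$ persists if either particle is replaced by its barycenter. Inserting $\bar K_t(0)$, we find that \emph{any} random coupling $\pi$ of $K_t(z)$ and $K_t(0)$ satisfies
\begin{equation}\label{eq:anycoupling}
\Big(\E\int|y-y'|^q\dd\pi\Big)^{1/q}\le C\big(|z|+(qt)^{1/\gamma}\big).
\end{equation}

Set
\[
\sigma_t^z:=K_t(z)-K_t(0),\qquad \Delta_t(z):=\tfrac12\|\sigma^z_t\|\in[0,1],\qquad (\sigma\star f)(x):=\int f(x+y)\,\sigma(\mathrm dy).
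\]
By (K1), $\Delta_t(z)$ is nonincreasing in $t$. By homogeneity,
\begin{equation}\label{eq:Sp}
S_p(t,z)=\E\|\sigma^z_t\star\theta_0\|_{L^p_x}^p\le2^p\,\E[\Delta_t(z)^p]\,\|\theta_0\|^p_{L^p_x}.
\end{equation}
In the same way, $F_t(z):=\E\langle\theta_t(\cdot+z),\theta_t\rangle$ equals $\E F_0(Z^z_t)$. Note that $S_2(t,z)=2(F_t(0)-F_t(z))$.

For $\kappa\in(0,1/2]$, let $Z^{\kappa,z}$ be the diffusion started at $z$ with the uniformly elliptic generator $Q_\kappa:D^2$, where $Q_\kappa:=(1-\kappa)Q+\kappa\mathsf C(0)$. For Schwartz data, $F^\kappa_t(z):=\E F_0(Z^{\kappa,z}_t)$ is the bounded classical solution of $\partial_tF^\kappa=Q_\kappa:D^2F^\kappa$. By \cite[Lemmas 2.8, 2.12 and Section 4.3]{DGP25}, it is the correlation function of a diffusive approximation of $\theta$ that converges in $L^2_{\omega,x}$ at each time. Hence
\begin{equation}\label{eq:Fconv}
F^\kappa_t\to F_t\quad\text{uniformly on $\R^d$ as }\kappa\to0 .
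\end{equation}

\section{Endpoint regularization}\label{sec:endpoint}

\subsection{A conserved quantity}
For $\kappa\in[0,1/2]$, let $b^\kappa_L,b^\kappa_N\asymp\kappa+(1\wedge r)^{2\alpha}$ be the coefficients of $Q_\kappa$. Define
\[
k_\kappa(\rho,r):=\frac1{b_L^\kappa(\rho)}\exp\Big(-(d-1)\int_\rho^r\frac{b_N^\kappa(u)}{u\,b_L^\kappa(u)}\dd u\Big),\qquad
\mathcal G_\kappa g(r):=\int_0^r\!\!\int_0^{r'}k_\kappa(\rho,r')g(\rho)\dd\rho\dd r'.
\]
For $\kappa>0$ and continuous $g$, the function $\mathcal G_\kappa g(|z|)$ is the unique radial $C^2$ solution of $Q_\kappa:D^2u=g(|z|)$ with $u(0)=0$. Put $\phi_\kappa:=\mathcal G_\kappa1$ and $\phi:=\phi_0$.

\begin{lemma}\label{lem:phi}
Uniformly in $\kappa$ and $r>0$, we have $\phi_\kappa'(r)\asymp r/b^\kappa_L(r)$ and $\phi_\kappa(r)\asymp r^2/b^\kappa_L(r)$. Moreover $2\tilde c\,\phi(r)/r^\gamma\to1$ as $r\to0$, and
\begin{equation}\label{eq:conserved}
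\E\phi(|Z^z_t|)=\phi(|z|)+t\qquad\text{for all }z\in\R^d,\ t\ge0.
\end{equation}
Finally, $\E|Z^0_t|\ge ct^{1/\gamma}$ for small $t$.
\end{lemma}

\begin{proof}
By \eqref{eq:b} and \eqref{eq:ctilde}, there are $\eps,r_0\in(0,1)$ such that $u\,\partial_ub_L^\kappa-(d-1)b_N^\kappa\le(1-\eps)b_L^\kappa$ for $u\le r_0$ and all $\kappa$. On $[r_0,\infty)$ we have $b_L^\kappa\asymp1$. Therefore
\begin{equation}\label{eq:kbound}
b_L^\kappa(r)k_\kappa(\rho,r)=\exp\int_\rho^r\frac{u\,\partial_ub_L^\kappa-(d-1)b_N^\kappa}{u\,b_L^\kappa}\dd u\le C(r/\rho)^{1-\eps}.
\end{equation}
The left-hand side is at least $c$ when $\rho\ge r/2$. Integration gives the bounds on $\phi_\kappa'$. Those on $\phi_\kappa$ follow from $c(\rho/r)^{2\alpha}\le b^\kappa_L(\rho)/b^\kappa_L(r)\le C$ for $\rho\le r$. As $r\to0$ we have $b_L(r)k_0(ur,r)\to u^{(d-1)\beta-2\alpha}$, and dominated convergence gives the asymptotics of $\phi$.

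For $\kappa>0$, It\^o's formula gives $\E\phi_\kappa(|Z_t^{\kappa,z}|)=\phi_\kappa(|z|)+t$. By \eqref{eq:Fconv} with Gaussian data, $|Z^{\kappa,z}_t|\to|Z^z_t|$ in law, and all moments are bounded uniformly in $\kappa$. By \eqref{eq:kbound}, $\phi_\kappa\to\phi$ locally uniformly, and $\phi_\kappa\le C(r^\gamma+r^2)$. This proves \eqref{eq:conserved}. Since $\E|Z^0_t|^2=o(t)$ by \eqref{eq:pair}, we deduce $\E|Z^0_t|^\gamma\ge ct$ for small $t$. The last claim follows from \eqref{eq:pair} and the Paley--Zygmund inequality.
\end{proof}

\subsection{Proof of Theorem \ref{thm:endpoint}}
Let $\|\theta_0\|_{L^2_x}=1$, and let $f_t(r)$ and $f^\kappa_t(r)$ be the spherical means of $F_t$ and $F_t^\kappa$. They are bounded by $1$.

\emph{Step 1: the bounds \eqref{eq:endpoint}.} By density we may take Schwartz data. Fix $\kappa>0$, and let $Z,Z'$ be independent copies of the diffusion, started at $z$ and at $0$. The process $M=\phi_\kappa(|Z|)-\phi_\kappa(|Z'|)$ is a local martingale. Let $\tau$ be its first zero. Lemma \ref{lem:phi} gives $b_L^\kappa(\phi_\kappa')^2\ge c\phi_\kappa$, so $\dd\langle M\rangle\ge2cM\dd s$ before $\tau$. The function
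\[
\psi(s,y)=1-\exp\Big(-\frac y{c(t-s)+\eps}\Big)
\]
is concave in $y$ and solves $\partial_s\psi+cy\,\partial_y^2\psi=0$. Hence $\psi(s,M_{s\wedge\tau})$ is a supermartingale on $[0,t]$. Letting $\eps\to0$, we get $\PP(\tau>t)\le\phi_\kappa(|z|)/(ct)$. The bounded martingale $f^\kappa_{t-s}(|Z'_s|)-f^\kappa_{t-s}(|Z_s|)$ vanishes at time $\tau$ if $\tau\le t$. Optional stopping and the limit $\kappa\to0$ give
\[
f_t(0)-f_t(r)\le C\phi(r)/t .
\]
Next, integrate the equation for $f^\kappa$ in time and apply $\mathcal G_\kappa$. Passing to the limit by \eqref{eq:kbound}, we obtain
\begin{equation}\label{eq:integrated}
\int_0^t\big(f_s(0)-f_s(r)\big)\dd s=\mathcal G_0(f_0-f_t)(r)\le2\phi(r).
\end{equation}
This proves \eqref{eq:endpoint} for spherical means. Averaging $S_2(t,z)\le2S_2(t,w)+2S_2(t,z-w)$ over $|w|\le|z|$ proves it for each $z$.

\emph{Step 2: the bounds \eqref{eq:smoothing}.} By (K1) and (K2) we may assume $t\le1$. Integrating $S_2(t,z)\le C\min(1,|z|^\gamma/t)$ against $|z|^{-d-2s}$ gives the $H^s_x$ bound.

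For the $L^\infty_x$ bound we use Moser iteration, as in \cite{DGP25,GLP26}. Fix $s=(1-\alpha)/2$ and $\chi=d/(d-2s)$. The Sobolev embedding and the inequality $|K_uf|^{q/2}\le K_u|f|^{q/2}$ give
\[
\E\|K_uf\|^2_{L^{\chi q}_x}\le(Cu^{-2s/\gamma})^{2/q}\|f\|_{L^q_x}^2,\qquad q\ge2,\ u\le1 .
\]
Compose these bounds over independent intervals, with $q=2\chi^j$ and $u=2^{-j-1}t$ for $j<n$, and use (K2) on the remaining interval. Since $2s\sum_{j\ge0}\chi^{-j}=d$, we get $\E\|\theta_t\|^2_{L_x^{2\chi^n}}\le Ct^{-d/\gamma}$ for all $n$. Fatou's lemma concludes the step.

\emph{Step 3: Yaglom's law, integrated in time.} Put $G(z)=\int_0^tS_2(s,z)\dd s$ and $\mathcal E=F_0(0)-F_t(0)$. By \eqref{eq:integrated} and the continuity of $f_0-f_t$, the spherical mean of $G$ equals $(\mathcal E/\tilde c+o(1))r^\gamma$. By \eqref{eq:Fconv}, $Q:D^2G=2(F_0-F_t)$ in distributions away from the origin.

The function $\sqrt G$ is even and subadditive. So, by \eqref{eq:endpoint}, the functions $r^{-\gamma}G(r\,\cdot)$ are locally bounded and equicontinuous as $r\to0$. Any limit point $G_*$ is even and bounded by $C|z|^\gamma$. By \eqref{eq:b}, it solves
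\[
c_Lr^{2\alpha}\Big(\partial_r^2+\beta\frac{d-1}r\partial_r+\frac\beta{r^2}\Delta_{\mathbb S^{d-1}}\Big)G_*=2\mathcal E\qquad\text{on }\R^d\setminus\{0\}.
\]
The coefficient of a spherical harmonic of degree $l\ge2$ is thus a combination of two powers $r^\lambda$. Here $\lambda$ runs over the two distinct real roots of
\[
\pi_l(\lambda)=\lambda(\lambda-1)+(d-1)\beta\lambda-\beta l(l+d-2),
\]
which are the anisotropic exponents of the physics literature \cite{FGV01}. Since $\beta\ge(1+2\alpha)^{-1}>(1-2\alpha)_+$,
\[
\pi_l(\gamma)\le\pi_2(\gamma)=2(1-\alpha)(1-2\alpha)-2\beta\big(1+(d-1)\alpha\big)<0 .
\]
So $\gamma$ is not a root, and the bound $Cr^\gamma$ on all of $(0,\infty)$ forces the coefficient to vanish. Degree one is excluded by evenness. Hence $G_*$ is radial, and $G(z)/|z|^\gamma\to\mathcal E/\tilde c$ as $z\to0$.

\emph{Step 4: fixed times.} By (K1), linearity and \eqref{eq:endpoint},
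\[
\big|S_2(t+u,z)^{1/2}-S_2(t,z)^{1/2}\big|^2\le C|z|^\gamma t^{-1}\,\E\|K_u\theta_0-\theta_0\|_{L^2_x}^2 .
\]
The last expectation is at most $2-2\langle P_u\theta_0,\theta_0\rangle$, which tends to $0$ with $u$. Thus the functions $|z|^{-\gamma}S_2(\cdot,z)$ are locally bounded and equicontinuous on $(0,\infty)$. Step 3 identifies the primitive of every limit point. This proves the $C^1$ regularity and the identity in \eqref{eq:yaglom}.

It remains to prove positivity. By \eqref{eq:Sp} and Plancherel's theorem, $S_2$ is monotone in $|\hat\theta_0|$. Displaying the datum in the notation and using Jensen's inequality, for $s<t$ we have
\[
S_2(t,z;\theta_0)\ge S_2(s,z;P_{t-s}\theta_0)\ge S_2(s,z;P_t\theta_0).
\]
Average over $s\in(0,t)$ and apply Step 3 to $P_t\theta_0\neq0$. The resulting limit is positive, because every nonzero datum strictly loses mean energy \cite[Theorem 1.1]{DGP25}. \qed

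\section{Merging and separation of particles}\label{sec:particles}

\subsection{Merging}
Kernels issued from nearby points are close in total variation. We do not assume that they have densities.

\begin{lemma}\label{lem:merge}
The quantity $\varpi(\rho):=\sup\{\E\Delta_t(z):0<t\le1,\ |z|\le\rho t^{1/\gamma}\}$ tends to $0$ as $\rho\to0$.
\end{lemma}

\begin{proof}
Let $\ell=t^{1/\gamma}$, let $f$ be a bounded probability density supported in $B(0,\ell)$, and let $g=K_tf$. Set $A=\sup_{u\le1}u^{d/\gamma}\E\|K_uf\|_{L^\infty_x}<\infty$. Interpolation between $L^1_x$ and $L^\infty_x$ gives $\E\|K_uf\|_{L^2_x}\le(Au^{-d/\gamma})^{1/2}$. Splitting the time interval in two and using \eqref{eq:smoothing}, we get $A\le CA^{1/2}$, so $A\le C$. The same splitting and \eqref{eq:endpoint} now give
\begin{equation}\label{eq:L1L2}
\E\|\delta_zg\|_{L^2_x}\le C\rho^{\gamma/2}\ell^{-d/2},\qquad|z|\le\rho\ell,\ \rho\le1.
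\end{equation}

To pass to $L^1_x$, we localize $g$. For $M\ge2$, let $N(x)$ be the volume of $\{x':|\bar K_t(x')-\bar K_t(x)|\le2M\ell\}$. By \eqref{eq:pair}, a point $x'$ with $|x'-x|\ge4M\ell$ belongs to this set with probability at most $C_q(\ell/|x'-x|)^{q(1-\alpha)}$. Taking $q$ large gives $\E N(x)\le C(M\ell)^d$. Consider the random set
\[
O=\{x:|\bar K_t(x)|\le M\ell,\ N(x)\le M^{d+1}\ell^d\}.
\]
We have $|O|\le N(x)$ for any $x\in O$, so $|O|\le M^{d+1}\ell^d$. By homogeneity and $\int f=1$,
\begin{equation}\label{eq:localize}
\E\int_{O^c}g\le\E K_t\big(0,B(\bar K_t(0),(M-1)\ell)^c\big)+\PP\big(N(0)>M^{d+1}\ell^d\big)\le C/M .
\end{equation}
Using \eqref{eq:L1L2} on $O\cup(O-z)$ and \eqref{eq:localize} outside, we obtain
\[
\E\|\sigma_t^z\star f\|_{L^1_x}=\E\|\delta_zg\|_{L^1_x}\le CM^{(d+1)/2}\rho^{\gamma/2}+C/M .
\]
Let $f$ tend to a Dirac mass and apply Fatou's lemma. Then let $\rho\to0$, and finally $M\to\infty$.
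\end{proof}

\begin{remark}[Optimality of the rates]\label{rem:optimal}
Let $\theta_0=\psi(\cdot/\ell)$, where $0\le\psi\le1$ is a smooth bump supported in the unit ball, and let $t=\eps\ell^\gamma$. By \eqref{eq:pair}, $|F_t(z)-F_0(z)|\le C\sqrt\eps\,\ell^d$ for $|z|\le3\ell$. For a fixed small $\eps$, it follows that $F_t(0)\ge c\ell^d$ and that $S_2(t,z)\ge c\ell^d$ for $2\ell\le|z|\le3\ell$. The proof of \eqref{eq:localize} only uses $t\le\ell^\gamma$, so
\[
c\ell^d\le F_t(0)\le M^{d+1}\ell^d\,\E\|\theta_t\|^2_{L^\infty_x}+C\ell^d/M .
\]
Taking $M$ large gives $\E\|\theta_t\|_{L^\infty_x}^2\ge c$. As $\ell\to0$, these data attain the three fixed-time bounds in \eqref{eq:endpoint} and \eqref{eq:smoothing}, up to constants.
\end{remark}

\subsection{Separation}
For $p\ge2$ define
\[
\Gamma(p):=\begin{cases}(\log p)^{1-2\alpha}&\text{if }\alpha<1/2,\\ (\log\log(p+2))^2&\text{if }\alpha=1/2,\\ 1&\text{if }\alpha>1/2.\end{cases}
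\]
The following estimate is proved in Appendix \ref{app}.

\begin{lemma}\label{lem:cloud}
Let $X^1,\dots,X^n$, $n\ge2$, be continuous local martingales in $\R^d$ such that $\dd\langle X^i-X^j\rangle\le A|X^i-X^j|^{2\alpha}\dd t$ for all $i,j$. Put $\diam_t=\max_{i,j}|X_t^i-X_t^j|$ and suppose $\diam_0\le D_0$. Then, for every $q<\infty$,
\[
\Big\|\sup_{t\le T}\diam_t\Big\|_{L^q_\omega}\le C(q,A,\alpha,d)\,\big(D_0+(T\,\Gamma(n))^{1/\gamma}\big).
\]
\end{lemma}

For $\alpha>1/2$, letting $n\to\infty$ in (K3) shows that $\supp K_t(x)$ is compact, with diameter at most $C_qt^{1/\gamma}$ in $L^q_\omega$.

We use the lemma to estimate the probability that the flow pulls two regions apart almost rigidly. For a unit vector $e$ and $\delta\in(0,1/2]$, put $H_\pm=\{y:\pm e\cdot y\ge\delta,\ |y|\le1/\delta\}$.

\begin{lemma}\label{lem:separate}
Let $M\ge1$, $R\le1$ and $\eps\in(0,1/2]$. There are $C=C(\delta,M)$ and $T=T(\delta,M,R,\eps)\le R^\gamma$ with the following property. Let $\mu,\mu'$ be probability measures. With probability at least $\exp(-C\Gamma(1/\eps))$, there is $y_0\in\R^d$ such that
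\begin{gather}
\sum_\pm\int_{RH_\pm}K_T\big(x,B(y_0+x\pm MRe,R/2)^c\big)\,\mu(\mathrm dx)\le\eps,\label{eq:sep1}\\
\int|y-y_0|^2\,(\mu'K_T)(\mathrm dy)\le2\int|x|^2\mu'(\mathrm dx)+CR^2.\label{eq:sep2}
\end{gather}
\end{lemma}

\begin{proof}
In this proof constants may depend on $\delta$ and $M$. Choose a smooth compactly supported field $u$ with $u(0)=0$ that equals $\pm Me$ on the $\delta/2$-neighbourhood of $H_\pm\pm[0,M]e$. If $\eta>0$ we take $u$ divergence-free, by cutting off the antisymmetric potentials $\pm M(e\otimes y-y\otimes e)/(d-1)$. If $\eta=0$ we take a gradient, by cutting off $\pm Me\cdot y$. The formula for $\hat{\mathsf C}$ shows that $u(\cdot/R)$ has squared Cameron--Martin norm at most $CR^{-2\alpha}$.

Let $n=\lceil1/\eps\rceil$ and $T=(\rho R)^\gamma/\Gamma(n)$, where $\rho=\rho(\delta,M)$ will be small. Take a particle $X^0$ started at $0$, and particles $X^1,\dots,X^n$ started at independent samples $x_i$ of $\mu$. By Girsanov's theorem, there is a probability $\QQ$ under which $W$ acquires on $[0,T]$ the drift
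\[
\frac RT\,u\Big(\frac{y-X^0_t}R\Big).
\]
Its density depends only on $(W,X^0)$, and
\begin{equation}\label{eq:cost}
\E[(\mathrm d\QQ/\mathrm d\PP)^2]\le\exp(CR^\gamma/T)=\exp(C\rho^{-\gamma}\Gamma(n)).
\end{equation}

For $x_i\in RH_\pm$, put $N^i_t=X^i_t-X^0_t\mp MRe\,t/T$. Stop all these processes at the first time $\tau$ at which some $|N^i-x_i|$ reaches $\delta R/2$. The stopped processes are $\QQ$-martingales with $\langle N^i\rangle_T\le CR^{2\alpha}T$, and $N^i-N^j=X^i-X^j$ for indices of the same sign. Split $RH_\pm$ into at most $C\rho^{-d}$ pieces of diameter at most $\rho R$, and condition on the starting points. In each piece, apply Lemma \ref{lem:cloud} to its particles and the bracket bound to one of them. This gives
\[
\Big\|\max_{x_i\text{ in the piece}}\ \sup_{t\le\tau\wedge T}|N^i_t-x_i|\Big\|_{L^q(\QQ)}\le C_q\rho^{1-\alpha}R .
\]
Hence $\QQ(\tau\le T)\le C_q\rho^{q(1-\alpha)-d}\le1/10$, for $q$ large and then $\rho$ small.

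Let $\Theta$ be the left-hand side of \eqref{eq:sep1} with $y_0=X^0_T$. Under $\QQ$, given $(W,X^0)$, the pairs $(x_i,X^i_T)$ are still independent with law $\mu(\mathrm dx)K_T(x,\mathrm dy)$. Thus $\E_\QQ(1-\Theta)^n\ge9/10$. Since $(1-\eps)^n<2/5$, we get $\QQ(\Theta\le\eps)\ge1/2$.

For a particle $X$ started at any point $x$, let $Y=X-X^0$. Its total drift is at most $CR$, and $\dd\langle Y\rangle\le CR^{-\gamma}(R^2+|Y|^2)\dd t$. Gr\"onwall's lemma gives $\E_\QQ|Y_T-x|^2\le CR^2+C\rho^\gamma|x|^2$. Integrate against $\mu'$, apply Markov's inequality, and use $|Y_T|^2\le\frac32|x|^2+3|Y_T-x|^2$. For small $\rho$, this shows that \eqref{eq:sep2} holds with $\QQ$-probability at least $3/4$. Both conclusions therefore hold with $\QQ$-probability at least $1/4$. The lemma follows from \eqref{eq:cost} and the Cauchy--Schwarz inequality.
\end{proof}

We shall twice use the following consequence. Suppose that $0\ne\sigma\in\cM_0$, that $\|\sigma\|\le3$, and that $|\sigma|$ gives mass $O(\delta)$ to the complement of $RH_+\cup RH_-$. Apply the lemma with $\eps=\delta$ and $\mu=\mu'=|\sigma|/\|\sigma\|$, and discard the mass that misses its target. With probability at least $c(\delta,M)$, we obtain \eqref{eq:sep2} and signed measures $\sigma_\pm$ such that
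\begin{equation}\label{eq:clouds}
\begin{gathered}
\|\sigma K_T-\sigma_+-\sigma_-\|=O(\delta),\qquad \supp\sigma_\pm\subset B(y_0\pm MRe,2R/\delta),\\
\|\sigma_\pm\|\le3,\qquad\sigma_\pm(\R^d)=\pm\sigma\{e\cdot y>0\}+O(\delta).
\end{gathered}
\end{equation}
The constants in $O(\delta)$ do not depend on $M$.

\section{Anomalous scaling}\label{sec:anomalous}

For $\sigma\in\cM_0$ and $R>0$, we introduce a weak and a strong measure of size:
\begin{gather*}
\fq(\sigma)^2:=-\iint|y-y'|^\gamma\sigma(\mathrm dy)\sigma(\mathrm dy')=c_{d,\gamma}\int\frac{|\hat\sigma(\xi)|^2}{|\xi|^{d+\gamma}}\dd\xi,\\
\fn_R(\sigma):=R^{1-\alpha}\min_x\int\Big(1+\frac{|y-x|^2}{R^2}\Big)|\sigma|(\mathrm dy).
\end{gather*}
Both are translation invariant and homogeneous of degree one. In the proofs we may therefore normalize $\sigma$ so that
\begin{equation}\label{eq:normal}
\int(1+|y|^2/R^2)\,|\sigma|(\mathrm dy)=1,\qquad\fn_R(\sigma)=R^{1-\alpha}.
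\end{equation}
Then $|\hat\sigma(\xi)|\le\min(1,R|\xi|)$, which shows that $\fq\le C\fn_R$. For $T\le R^\gamma$, \eqref{eq:pair} gives
\begin{equation}\label{eq:second}
\E\int|y-\bar K_T(0)|^2\,|\sigma K_T|(\mathrm dy)\le CR^2,\qquad\text{hence}\qquad\E\,\fn_R(\sigma K_T)\le C\fn_R(\sigma).
\end{equation}
The first lemma says that $\fn$ contracts unless $\fq$ is comparable to it. The second says that in the remaining case $\fq$ contracts.

\begin{lemma}\label{lem:DF}
There are $L,C_1>1$ such that, for all $\sigma\in\cM_0$ and $R\le1$,
\[
\E\,\fn_{LR}(\sigma K_{R^\gamma})\le\tfrac12\fn_R(\sigma)+C_1\fq(\sigma).
\]
\end{lemma}

\begin{proof}
Assume \eqref{eq:normal}. By \eqref{eq:second}, the left-hand side is at most $(LR)^{1-\alpha}(\E\|\sigma K_{R^\gamma}\|+CL^{-2})$. Fix $L$ with $CL^{-1-\alpha}\le1/4$. Let $\chi$ be a standard mollifier supported in $B(0,\delta R)$. Then
\[
\E\|(\sigma-\sigma*\chi)K_{R^\gamma}\|\le2\varpi(\delta).
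\]
The mass of $|\sigma*\chi|$ outside $B(0,2R/\delta)$ is at most $\delta^2$. By Plancherel's theorem, $\|\sigma*\chi\|^2_{L^2_x}\le C(\delta R)^{-d-\gamma}\fq(\sigma)^2$. Using the Cauchy--Schwarz inequality inside the ball, we get
\[
\E\|\sigma K_{R^\gamma}\|\le2\varpi(\delta)+\delta^2+C_\delta R^{\alpha-1}\fq(\sigma).
\]
By Lemma \ref{lem:merge}, we can choose $\delta$ with $L^{1-\alpha}(2\varpi(\delta)+\delta^2)\le1/4$.
\end{proof}

\begin{lemma}\label{lem:fluct}
For every $\eps>0$ there is $c_\eps>0$ such that
\[
\E\,\fq(\sigma K_{R^\gamma})\le\big(1-c_\eps\one_{\{\fq(\sigma)\ge\eps\fn_R(\sigma)\}}\big)\fq(\sigma)+o(1)\,\fn_R(\sigma),
\]
where $o(1)\to0$ as $R\to0$, uniformly in $\sigma\in\cM_0$.
\end{lemma}

\begin{proof}
Assume \eqref{eq:normal}. By Lemma \ref{lem:phi}, for each $\delta>0$ we have $|r^\gamma-2\tilde c\phi(r)|\le\delta r^\gamma+C_\delta r^2$ on $\R_+$. So \eqref{eq:conserved} and \eqref{eq:pair} give, uniformly in $z$ and $T\le R^\gamma$,
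\[
\E|Z^z_T|^\gamma=|z|^\gamma+2\tilde cT+o(1)R^\gamma(1+|z|^2/R^2).
\]
Put $z=y-y'$ and integrate against $-\sigma\otimes\sigma$. The constant term disappears, and we get
\begin{equation}\label{eq:martingale}
\E\,\fq(\sigma K_T)^2=\fq(\sigma)^2+o(1)\,\fn_R(\sigma)^2,\qquad T\le R^\gamma .
\end{equation}
This proves the lemma when $\fq(\sigma)<\eps\fn_R(\sigma)$.

Suppose now that $\fq(\sigma)\ge\eps R^{1-\alpha}$, and let constants depend on $\eps$. We claim that for some $T\le R^\gamma$,
\begin{equation}\label{eq:jump}
\PP\big(\fq(\sigma K_T)\ge2\fq(\sigma)\big)\ge c .
\end{equation}
Since $|\hat\sigma(\xi)|\le\min(1,R|\xi|)$, frequencies with $R|\xi|$ very small or very large contribute little to $\fq(\sigma)^2$. So there is $\xi\neq0$ with $|\xi|\le C/R$ and $|\hat\sigma(\xi)|\ge c$. Put $e=\xi/|\xi|$ and $a(r)=\sigma\{e\cdot y>rR\}$. Integration by parts and \eqref{eq:normal} give
\[
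c\le|\hat\sigma(\xi)|\le R|\xi|\int_\R|a(r)|\dd r,\qquad|a(r)|\le(1+r^2)^{-1}.
\]
Hence $\{r:|r|\le C,\ |a(r)|\ge c\}$ has measure at least $c$. By Fubini's theorem, for any $\delta\le1/2$ this set contains an $r$ with $|\sigma|\{|e\cdot y-rR|<\delta R\}\le C\delta$. Move the origin to $rRe$. Chebyshev's inequality gives $|\sigma|\{|y|>R/\delta\}\le C\delta^2$, so \eqref{eq:clouds} holds with probability at least $c(\delta,M)$. On this event,
\[
|\widehat{\sigma K_T}(\xi')|\ge2|a(r)\sin(MR\,e\cdot\xi')|-C\delta-\frac C{M\delta}\qquad\text{for }|\xi'|\le\frac1{MR}.
\]
Fix $\delta$ small. For all large $M$, the right-hand side is at least $c$ where $MR\,e\cdot\xi'\ge1/2$. Thus $\fq(\sigma K_T)^2\ge c(MR)^\gamma$, with $c$ independent of $M$. Since $\fq(\sigma)^2\le CR^\gamma$, a large choice of $M$ proves \eqref{eq:jump}.

Let $Y=\fq(\sigma K_T)/\fq(\sigma)$. By \eqref{eq:martingale} and \eqref{eq:jump},
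\[
2\E Y=1+\E Y^2-\E(Y-1)^2\le2-c+o(1).
\]
Finally, apply \eqref{eq:martingale} conditionally on the interval $[T,R^\gamma]$. By \eqref{eq:second}, the mean of $\fq$ increases by at most $o(1)\fn_R(\sigma)$ on this interval.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:anomalous}]
Take $\eps=1/(4C_1)$, $\vartheta=c_\eps/C_1$ and $\mathcal L_R=\fq+\vartheta\fn_R$. Add $\vartheta$ times the bound of Lemma \ref{lem:DF} to that of Lemma \ref{lem:fluct}. If $\fq\ge\eps\fn_R$, the term $\vartheta C_1\fq$ is cancelled by $-c_\eps\fq$. Otherwise it is at most $\vartheta\fn_R/4$. In both cases, for $R$ below some $R_*>0$,
\[
\E\,\mathcal L_{LR}(\sigma K_{R^\gamma})\le\fq(\sigma)+\tfrac45\vartheta\,\fn_R(\sigma)\le L^{-\eps_0}\mathcal L_R(\sigma).
\]
Here $\eps_0>0$ exists because $\fq\le C\fn_R$.

Iterate from $\sigma^z_0$, with scales $R_j=L^j|z|$. Stop at the last $k$ with $R_k\le c\ell_t$, where $c\le R_*$ is so small that $\sum_{j<k}R_j^\gamma\le t$. Since $\mathcal L_{|z|}(\sigma_0^z)\le C|z|^{1-\alpha}$, we obtain $R_k^{1-\alpha}\E\Delta_t(z)\le CL^{-k\eps_0}|z|^{1-\alpha}$. That is,
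\[
\E\Delta_t(z)\le C(|z|/\ell_t)^{1-\alpha+\eps_0},
\]
a bound which is trivial if $|z|>c\ell_t$. Now \eqref{eq:Sp} gives \eqref{eq:L1}. H\"older's inequality gives $S_p\le S_1^{2-p}S_2^{p-1}$ for $1\le p\le2$, and $S_p\ge S_2^{p-1}S_1^{2-p}$ for $p\ge2$. The bounds on $\zeta_p^\pm$ follow from \eqref{eq:L1} and \eqref{eq:yaglom}.
\end{proof}

\section{Moments of high order}\label{sec:high}

\subsection{Steering a particle}
In this subsection and the next, $\alpha\le1/2$, so that $\gamma\ge1$. Call a pair $(\Lambda,v)$ \emph{attainable} if, for all small $t$, there is a random probability measure $\nu$, determined by the noise on $[0,t]$, such that
\[
\nu\le\Lambda K_t(0),\qquad\Big|\E\int y\,\nu(\mathrm dy)\Big|\ge vt^{1/\gamma}.
\]
By isotropy and convexity, any mean of length at most $vt^{1/\gamma}$ can then be prescribed. Shifting the noise gives such a measure for every starting time and point. We call a sample $Y$ from it a \emph{steered step}. If $X$ is a conditionally independent ordinary step from the same point, then $\E|Y-X|^q\le\Lambda\E|Z^0_t|^q$. Hence
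\begin{equation}\label{eq:steer}
\|Y-X\|_{L^q_\omega}\le C\Lambda q\,t^{1/\gamma},\qquad q\ge2.
\end{equation}

\begin{lemma}\label{lem:speed}
The pair $(2,v_0)$ is attainable for some $v_0>0$. If $\alpha=1/2$, then for every $v$ there is $\Lambda$ such that $(\Lambda,v)$ is attainable.
\end{lemma}

\begin{proof}
Of two conditionally independent samples of $K_t(0)$, keep the one with the larger first coordinate. Its conditional law is at most $2K_t(0)$. Its first coordinate has mean $\frac12\E|e_1\cdot Z_t^0|\ge v_0t^{1/\gamma}$, by isotropy and Lemma \ref{lem:phi}.

Let $\alpha=1/2$, so $\gamma=1$, and let $(\Lambda,v)$ be attainable with $v\ge v_0$. It suffices to increase $v$ by an amount independent of $(\Lambda,v)$. Take $0<a<\min(1,v_0)$, an integer $m\ge\Lambda^2$, and $\tau=t/m$. Let two particles $Y^\pm$ start at $0$ and make $m$ steered steps of duration $\tau$, with means $\tau(\sqrt{v^2-a^2}\,e_1\pm ae_2)$. Let $D_j$ be their difference after $j$ steps.

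Given the past, $D_{j+1}-D_j$ has mean $2a\tau e_2$. By \eqref{eq:steer}, it is within $C\Lambda\tau$ in $L^4_\omega$ of a copy of $Z_\tau^{D_j}-D_j$. Burkholder's inequality and \eqref{eq:pair} show that $A=\max_j\|D_j\|_{L^4_\omega}$ satisfies $A\le2t+C(tA+\Lambda^2t^2/m)^{1/2}$. Hence $A\le Ct$.

On the other hand, $Q(z)\ge c(|z|-|z|^2)I_d$ and $\E|Z^z_s|\ge|z|$, so
\[
\E|e_1\cdot(Z^z_\tau-z)|^2\ge c\tau\big(|z|-C|z|^2-C\tau^2\big).
\]
The sequence $e_1\cdot D_j$ is a martingale, and $\E|D_j|\ge2aj\tau$. Summing the variances of its increments gives
\[
\E|e_1\cdot D_m|^2\ge ca(1-1/m)t^2-Ct^3-C\Lambda^2t^2/m\ge c'at^2
\]
for $m$ large and $t$ small. Together with $A\le Ct$, H\"older's inequality yields $\E|e_1\cdot D_m|\ge ca^{3/2}t$.

Now keep the particle $Y^\pm$ with the larger first coordinate. Its conditional law is at most $2\Lambda^mK_t(0)$, and its first coordinate has mean
\[
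t\sqrt{v^2-a^2}+\tfrac12\E|e_1\cdot D_m|\ge t\big(v-a^2/v_0+ca^{3/2}\big).
\]
A small choice of $a$, depending only on the noise, finishes the proof.
\end{proof}

\subsection{Lower bounds on the exponents and H\"older continuity}

\begin{prop}\label{prop:high}
There are $c_*,C>0$ with the following property. For each attainable $(\Lambda,v)$ there are $n_0,C'\ge1$ such that, if $n\ge n_0$, $N:=c_*vn^{1-2\alpha}\ge1$ and $p\ge\exp(C'n)$, then
\[
\E\Delta_t(z)^p\le(C|z|/\ell_t)^N\qquad\text{for all }t>0,\ z\in\R^d.
\]
\end{prop}

\begin{proof}
\emph{Step 1: reduction to one scale.} We claim that it is enough to show
\begin{equation}\label{eq:onescale}
\E\Delta_{R^\gamma/N}(z)^p\le3A^{-N}\qquad\text{for }|z|\le R\le1,
\end{equation}
for a suitable $A$ depending only on the noise. Let $R_j=2^{-j}c\ell_t$, with $c\le1$ such that $\sum_jR_j^\gamma\le t$, and let $t_j=\sum_{i<j}R_i^\gamma/N$. We prove by induction that
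\[
\E\Delta_{t_j}(z)^p\le\big((|z|\vee R_j)/R_0\big)^N\qquad\text{for all }z.
\]
This is trivial for $j=0$, and it implies the proposition as $j\to\infty$. By monotonicity in time, the induction step only concerns $|z|\le R_j$. Let $T=R_j^\gamma/N$, and let $\pi$ be the maximal coupling of $K_T(z)$ and $K_T(0)$. Its mass off the diagonal is $\Delta_T(z)$. By (K1), the conditional Minkowski inequality and H\"older's inequality,
\[
\E\Delta_{t_{j+1}}(z)^p\le\E\Big[\Delta_T(z)^{p-1}\int\Big(\frac{|y-y'|\vee R_j}{R_0}\Big)^N\dd\pi\Big]\le(3A^{-N})^{1/2}\Big(\frac{C_2R_j}{R_0}\Big)^N.
\]
The last step uses the Cauchy--Schwarz inequality, $2p-2\ge p$, and \eqref{eq:anycoupling} with $q=2N$. The choice $A=12C_2^2$ closes the induction.

\emph{Step 2: a steered pair.} Let $0<|z|\le R\le1$ and put
\[
\ell=R/n,\qquad\tau=\ell^\gamma,\qquad\bar v=v/(4\sqrt d),\qquad m=\lceil3An/\bar v\rceil .
\]
We define a chain $(s,Y,\tilde Y)$, consisting of a clock and two positions, started at $(0,z,0)$. Write $U=(Y-\tilde Y)/\ell$. Each step uses the noise after time $s$, and primes denote values after the step. The constants $u_0,k_0,B$ below depend on $(\Lambda,v)$ but not on $n$ or $R$.

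If $|U|>u_0$, choose $e\in\{\pm e_1,\dots,\pm e_d\}$ maximizing $e\cdot U$, and advance the clock by $\tau$. Let $Y$ make a steered step with mean $-v\ell e$, and let $\tilde Y$ make an ordinary step. By \eqref{eq:pair} and \eqref{eq:steer}, conditionally on the past,
\[
\E(U'-U)=-ve,\qquad\|U'-U\|_{L^q_\omega}\le Cq(|U|^\alpha+\Lambda).
\]
Since $|U+w|\le|U|+U\cdot w/|U|+|w|^2/(2|U|)$, we obtain
\[
\E|U'|-|U|\le-v/\sqrt d+C|U|^{2\alpha-1}+C\Lambda^2/|U|\le-2\bar v
\]
if $u_0$ is large. When $\alpha=1/2$, this uses $v\ge1/c_*$ with $c_*$ small.

If $0<|U|\le u_0$, advance the clock by $k_0\tau$ and use the maximal coupling of the two kernels. By Lemma \ref{lem:merge}, we can fix $k_0$ so that $U'=0$ with conditional probability at least $1/2$, once $n$ is large. By \eqref{eq:anycoupling}, $\|U'\|_{L^q_\omega}\le C(u_0,k_0)\,q$.

Stop the chain when $U=0$ or $s\ge m\tau$. It makes at most $m$ steps. For large $n$ and small $c_*$, its final clock is at most
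\[
(m+k_0)\tau\le\frac{CAR^\gamma}{vn^{1-2\alpha}}\le T:=R^\gamma/N .
\]

\emph{Step 3: the pair meets with high probability.} Let
\[
V=n+|U|+B\one_{\{U\ne0\}}+\bar v s/\tau .
\]
For $B$ large, both kinds of step satisfy $\E(V'-V)\le-\bar v$, conditionally on the past. For $n\ge n_0$ they also satisfy $\|V'-V\|_{L^q_\omega}\le CqV^\alpha$ for all $q\ge2$. This $C$ is independent of $(\Lambda,v)$, because $V^\alpha\ge n^\alpha$ absorbs all the other constants. Put $\lambda=N/V$. Then $\lambda V^\alpha\le c_*vn^{-\alpha}$ is small, and $\lambda V^{2\alpha}\le c_*v$. Expanding the exponential, we find for small $c_*$ that
\[
\E(V'/V)^N\le\E\exp\big(\lambda(V'-V)\big)\le1-\lambda\bar v+C\lambda^2V^{2\alpha}\le1 .
\]
So $V^N$ is a supermartingale. Initially $V\le3n$, and $V\ge\bar vm\ge3An$ if the chain stops with $U\ne0$. The final state therefore satisfies $\PP(Y\ne\tilde Y)\le A^{-N}$.

\emph{Step 4: from meeting to overlap.} By (K1) and induction over the steps, the final state satisfies
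\[
\E[K_{s,T}(Y)\mid W]\le\Lambda^mK_T(z),\qquad\E[K_{s,T}(\tilde Y)\mid W]=K_T(0).
\]
Restricting to $\{Y=\tilde Y\}$ gives a common minorant, so $1-\Delta_T(z)\ge\Lambda^{-m}\PP(Y=\tilde Y\mid W)$. By Step 3, this conditional probability is at least $1/2$ outside an event of probability $2A^{-N}$. Thus
\[
\E\Delta_T(z)^p\le2A^{-N}+\exp(-p\Lambda^{-m}/2).
\]
This gives \eqref{eq:onescale} for $p\ge2\Lambda^mN\log A$, and hence for $p\ge\exp(C'n)$.
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorem \ref{thm:high}]
Since $|\theta_t|\le\|\theta_0\|_{L^\infty_x}$, Theorem \ref{thm:endpoint} gives $\zeta_p^-\ge\gamma$ for all $\alpha$ and all $p\ge2$. By \eqref{eq:Sp}, Proposition \ref{prop:high} gives $\zeta_p^-\ge N$. If $\alpha<1/2$ and $p$ is large, take $(\Lambda,v)=(2,v_0)$ and $n=\lfloor(\log p)/C'\rfloor$. If $\alpha=1/2$, then $N=c_*v$ is arbitrarily large by Lemma \ref{lem:speed}.
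\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:holder}]
By the above, there is $p>d+1$ with $\E\Delta_t(z)^p\le C\min(1,|z|/\ell_t)^{d+2}$. Let $h=1/p$. The embedding $W^{(d+1)/p,p}_x\subset C^h_x$ for seminorms, together with \eqref{eq:Sp}, gives
\[
\E[K_tf]_{C^h_x}^p\le C\int\frac{\E\|\delta_zK_tf\|_{L^p_x}^p}{|z|^{2d+1}}\dd z\le C\ell_t^{-d-1}\|f\|^p_{L^p_x}.
\]
By \eqref{eq:smoothing} and interpolation, $\E\|\theta_{t/2}\|^2_{L^p_x}\le C\ell_t^{-d(1-2/p)}\|\theta_0\|_{L^2_x}^2$. Composing the two bounds yields $\E[\theta_t]^2_{C^h_x}\le C\ell_t^{-d-2h}\|\theta_0\|^2_{L^2_x}$. The supremum norm is controlled by \eqref{eq:smoothing}.
\end{proof}

\subsection{Upper bounds on the exponents}
Now let $\alpha\in(0,1)$ be arbitrary. We shall keep the positive and negative parts of $\sigma^z_t$ apart over many scales. Mass that leaks at one scale could cancel the main part later, so it has to be collected from time to time.

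Fix $e=z/|z|$. We say that $\sigma\in\cM_0$ belongs to $\cD(a,R,\eps,I)$ if there are a point $x$ and probability measures $\nu_\pm$ on $B(x\pm Re,R/2)$ such that
\[
\|\sigma-a(\nu_+-\nu_-)\|\le\eps a,\qquad\int|y-x|^2\,|\sigma|(\mathrm dy)\le IaR^2 .
\]
Suppose that $\eps,R\le1$, so that $\|\sigma\|\le3a$. Apply Lemma \ref{lem:separate} with origin $x$, tolerance $\eps'$, and
\[
\delta=1/2,\qquad M=1,\qquad\mu=(\nu_++\nu_-)/2,\qquad\mu'=|\sigma|/\|\sigma\|.
\]
We obtain a constant $C_0\ge1$ and a time $T=T(R,\eps')\le R^\gamma$ such that
\begin{equation}\label{eq:doubling}
\PP\big(\sigma K_T\in\cD(a,2R,\eps+4\eps',I/2+C_0)\big)\ge\exp(-C\Gamma(1/\eps')).
\end{equation}
Fix $I_0=3C_0$ and $\eps_1=1/(4I_0+20)$. If $\sigma\in\cD(a,R,\eps_1,I_0)$, the remainder $\sigma-a(\nu_+-\nu_-)$ has absolute second moment about $x$ at most $(I_0+5)aR^2$. By the Cauchy--Schwarz inequality, its absolute first moment is at most $aR/2$. Hence
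\begin{equation}\label{eq:moment}
\Big|\int y\,\sigma(\mathrm dy)\Big|\ge aR/2 .
\end{equation}

\begin{lemma}\label{lem:clean}
There are $M,I_1\ge1$ and $c>0$ with the following property. For each $R\le1/M$ there is $T\le2(MR)^\gamma$ such that, for every $\sigma\in\cD(a,R,\eps_1,I_0)$,
\[
\PP\big(\sigma K_T\in\cD(a',MR,\eps_1/2,I_1)\text{ for some }a'\ge a/2\big)\ge c .
\]
\end{lemma}

\begin{proof}
Assume $a=1$ and let $\delta$ be small. By Fubini's theorem, there is $|r|<1/2$ such that the slab $\{|e\cdot(y-x)-rR|<\delta R\}$ has $|\sigma|$-mass at most $6\delta$. Move the origin to $x+rRe$. Then $a':=\sigma\{e\cdot y>0\}$ lies in $[1/2,3/2]$, and $|\sigma|\{|y|>R/\delta\}\le C\delta^2$. Thus \eqref{eq:clouds} and \eqref{eq:sep2} hold with probability at least $c(\delta,M)$. Condition on such an outcome.

Run the flow for a further time $(\sqrt MR)^\gamma$, and call the new independent kernel $K'$. Put $x_\pm=y_0\pm MRe$ and $x'=\bar K'(y_0)$. By the definition of $\varpi$ and by \eqref{eq:pair},
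\begin{gather*}
\E\|\sigma_\pm K'-\sigma_\pm(\R^d)K'(x_\pm)\|\le6\varpi\big(2/(\delta\sqrt M)\big),\\
\E K'\big(x_\pm,B(x'\pm MRe,MR/2)^c\big)\le CM^{-\gamma/2}.
\end{gather*}
Both bounds vanish as $M\to\infty$. By \eqref{eq:sep2} and \eqref{eq:pair}, the expected absolute second moment of the final measure about $x'$ is at most $C(\delta,M)R^2$. Take $M=M(\delta)$ large, and then $I_1$ large. By Markov's inequality, the final measure lies in $\cD(a',MR,C\delta,I_1)$ with conditional probability at least $1/2$. It remains to choose $\delta$ with $C\delta\le\eps_1/2$.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem \ref{thm:high}]
We must show that $\zeta_p^+\le C\Gamma(p)$. Let $J\ge p$ be the least integer with $2^{-J}I_1\le C_0$, and let $\eps'=\eps_1/(8J)$. Then $\Gamma(1/\eps')\le C\Gamma(p)$. A \emph{block} consists of one application of Lemma \ref{lem:clean}, followed by $J$ applications of \eqref{eq:doubling}. With probability at least $\exp(-CJ\Gamma(p))$, a block takes a given element of $\cD(a,R,\eps_1,I_0)$ into $\cD(a',2^JMR,\eps_1,I_0)$ for some $a'\ge a/2$.

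Start from $\sigma^z_0\in\cD(1,|z|/2,\eps_1,I_0)$ and put $R_k=(2^JM)^k|z|/2$. As long as $R_k\le1$, the first $k$ blocks take a deterministic time $t_k\le CR_k^\gamma$. By independence,
\[
\PP\big(\sigma^z_{t_k}\in\cD(a,R_k,\eps_1,I_0)\text{ for some }a\ge2^{-k}\big)\ge\exp(-CkJ\Gamma(p)).
\]
Let $k$ be the last index with $R_k\le R_*$, where $R_*=R_*(\theta_0,t,p)\le1/2$ is small enough that $t_k\le t/2$. Put $g=P_{t-t_k}\theta_0$. By \eqref{eq:Sp} and the conditional Jensen inequality, $S_p(t,z)\ge\E\|\sigma^z_{t_k}\star g\|^p_{L^p_x}$. On the event above, Taylor's formula and \eqref{eq:moment} give
\[
\|\sigma^z_{t_k}\star g\|_{L^p_x}\ge\tfrac12aR_k\inf_{|w|=1}\|w\cdot\nabla g\|_{L^p_x}-I_0aR_k^2\|D^2g\|_{L^p_x}.
\]
A nonzero $L^2_x$ function cannot be constant along a direction. By compactness, the infimum is therefore bounded below uniformly for $t-t_k\in[t/2,t]$, and $\|D^2g\|_{L^p_x}$ is bounded above. For small $R_*$, the right-hand side is thus at least $c(\theta_0,t,p)\,2^{-k}$. Since $kp\le kJ\le\log_2(1/|z|)$, we conclude that
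\[
S_p(t,z)\ge c(\theta_0,t,p)\,|z|^{C\Gamma(p)}\qquad\text{for all small }z.\qedhere
\]
\end{proof}

\appendix
\section{Proof of Lemma \ref{lem:cloud}}\label{app}

By scaling we may assume $A=T=1$, and we may take $q$ large. The hypothesis is preserved when we restart at a fixed time and condition on the past.

\subsection{The case $\alpha>1/2$}
Here $\gamma<1$. Let $a$ be the supremum of $\|\sup_{t\le1}\diam_t\|_{L^q_\omega}$ over all systems of at most $n$ martingales as in the lemma with $\diam_0\le1$. Then $a\ge1$, and $a<\infty$ by \eqref{eq:pair}. By scaling, the corresponding supremum for initial diameter $M$ and time $M^\gamma$ equals $Ma$. It suffices to bound $a$ independently of $n$.

Let $m=M^\gamma$ be a positive integer. Take a system with $\diam_0\le M$ and put $u_k=1\vee\sup_{t\le k}\diam_t$. At time $k$, divide the particles into at most $Cu_k^d$ groups of diameter at most $1$, and pick a representative in each. During $[k,k+1]$, the maximal diameter of a group has conditional $L^q_\omega$ norm at most $a$. By \eqref{eq:pair}, the displacement of a representative relative to $X^1$ has conditional norm at most $Cu_k^\alpha$. Taking the maximum over the groups costs a factor $Cu_k^\eps$, where $\eps=d/q<1-\alpha$. Since $\|u_k\|_{L^q_\omega}\le Ma$ for $k\le m$, we get
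\[
\|u_{k+1}-u_k\|_{L^q_\omega}\le C\|u_k^\eps(a+u_k^\alpha)\|_{L^q_\omega}\le C\big(a(Ma)^\eps+(Ma)^{\alpha+\eps}\big).
\]
Sum over $k<m$, take the supremum over systems, and divide by $M$:
\[
a\le1+CM^{\gamma-1+\eps}a^{1+\eps}+CM^{1-\alpha+\eps}a^{\alpha+\eps}.
\]
Choose $m=\lceil a^{\gamma/2}\rceil$, so that $M\asymp\sqrt a$. For $q$ large, both resulting powers of $a$ are smaller than $1$. Hence $a\le C$.

\subsection{The case $\alpha\le1/2$}
We use a chaining argument, in which each particle is approximated at each scale by a sequence of nearby leaders. Let $J\ge0$ be the least integer with $2^J\ge\log n$, and put
\[
\Sigma=\sum_{j=0}^J2^{j(1/2-\alpha)}\le C\sqrt{\Gamma(n)},\qquad D=D_0+(C_3\Sigma)^{1/(1-\alpha)},
\]
where $C_3\ge1$ will be large. For a path $N$ define
\[
\var_jN=\sum_{k<2^j}\ \sup_{t\in[s_k,s_{k+1}]}|N_t-N_{s_k}|,\qquad s_k=k2^{-j}.
\]
This seminorm is nondecreasing in $j$.

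\emph{Step 1: leaders.} At level $j\le J$, tile $\R^d$ by cubes of side $2^{-j}D$. A \emph{code} is a sequence $w=(w_k)_{k<2^j}$ in $\mathbb Z^d$, and we write $|w|_1=\sum_k|w_k|$. A code determines adapted leaders $a_k$ as follows. Set $a_{-1}=1$. At time $s_k$, take the cube containing $X^{a_{k-1}}$ and translate it by $2^{-j}Dw_k$. Let $a_k$ be the least index of a particle in the new cube, or $a_{k-1}$ if there is none. Let $Y^{j,w}$ be the local martingale starting at $0$ whose increments on $[s_k,s_{k+1}]$ are those of $X^{a_k}$.

For each $i$, there is a random code $w^j(i)$ for which the new cube is always the one containing $X^i_{s_k}$. Write $Y^{j,i}$ for the corresponding path, and set $Y^{J+1,i}=X^i-X_0^i$. Define the finite random variable
\[
V=D+\max_i\sum_{j=0}^J\var_j(Y^{j+1,i}-Y^{j,i}).
\]
By telescoping, $\var_j(X^i-Y^{j,i})\le V-D$. At each time $s_k$, particle $i$ is within $\sqrt d\,2^{-j}D$ of its new leader. Therefore its leaders at level $j$ satisfy
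\begin{equation}\label{eq:leaders}
\sum_k\sup_{t\in[s_k,s_{k+1}]}|X_t^i-X_t^{a_k}|\le CV,\qquad\text{and consequently}\qquad|w^j(i)|_1\le C2^jV/D .
\end{equation}
In particular, the time average of the distance from $X^i$ to its leader is at most $C2^{-j}V$. Since $2\alpha\le1$, Jensen's inequality gives
\begin{equation}\label{eq:bracket}
\langle Y^{j+1,i}-Y^{j,i}\rangle_1\le C(2^{-j}V)^{2\alpha}\le C(2^{-j}D)^{2\alpha}\,V/D .
\end{equation}
Here the bracket is computed for each deterministic pair of codes and then evaluated at the random pair. There are only countably many pairs.

\emph{Step 2: a union bound.} For every continuous local martingale $N$ in $\R^d$ and every $\lambda>0$,
\begin{equation}\label{eq:expo}
\E\exp\big(\lambda\var_jN-d\lambda^2\langle N\rangle_1\big)\le(4d)^{2^j}.
\end{equation}
Indeed, the factor belonging to one interval is bounded by a sum of $2d$ terms, one for each signed coordinate. Each term is the supremum of the square root of an exponential local martingale. By the maximal inequality, it has conditional mean at most $2$.

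Take $\lambda_j=2^{j/2}(2^{-j}D)^{-\alpha}$. For $j<J$, apply \eqref{eq:expo} to $N=Y^{j+1,w'}-Y^{j,w}$, and give it the weight $\exp(-C2^j-|w|_1-|w'|_1)$. For $j=J$, apply it to $N=X^i-Y^{J,w}$, with the weight $\exp(-C2^J-|w|_1)$. Let $\Xi$ be the weighted sum of all these exponentials. Since $n\le\exp(2^J)$, we have $\E\Xi\le1$ if $C$ is large.

Each term of the sum is at most $\Xi$. Taking logarithms and using \eqref{eq:leaders} and \eqref{eq:bracket}, we get, for all $i$ and $j$,
\[
\var_j(Y^{j+1,i}-Y^{j,i})\le C2^{j(1/2-\alpha)}D^\alpha\big(V/D+\log^+\Xi\big).
\]
Summing over $j$ gives $V\le D+(C/C_3)(V+D\log^+\Xi)$. For $C_3$ large, this implies $V\le D(2+\log^+\Xi)$, and so $\|V\|_{L^q_\omega}\le C_qD$.

Finally, by \eqref{eq:leaders} with $j=0$, every particle stays within $CV$ of one of at most $3^d$ leaders chosen at time zero. By \eqref{eq:pair}, the maximal distance between these leaders is at most $C_qD$ in $L^q_\omega$. Since $D\le D_0+C\Gamma(n)^{1/\gamma}$, the proof is complete. \qed

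\end{document}
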